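\documentclass[oneside,10pt]{amsart}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[Gibbs dynamics for the energy-critical wave equation]{Probabilistic global well-posedness for the radial energy-critical wave equation with Gibbs data at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the radial defocusing energy-critical wave equation on the unit ball in every dimension $d\geq3$. Its Gibbs measure lives below $H^{1/2}$ and is singular with respect to the Gaussian field. Below a fixed positive temperature, we prove almost sure global existence and uniqueness, invariance of the measure, and logarithmic bounds on the growth of the solutions. In dimension three this is the quintic endpoint, which lies outside the range treated by Burq--Tzvetkov and Bourgain--Bulut. The proof rests on a fluctuation-dissipation balance along light cones.
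\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
This paper concerns the nonlinear wave equation
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u+|u|^{q-2}u=0,\qquad q=\frac{2d}{d-2},\qquad (t,x)\in\R\times B^d,
\end{equation}
where $B^d$ is the unit ball of $\R^d$, $d\geq3$, and $u$ is real, radial and zero on $\partial B^d$. The equation is quintic for $d=3$ and cubic for $d=4$. It is energy-critical: the scaling $u\mapsto\lambda^{\frac{d-2}2}u(\lambda t,\lambda x)$ formally preserves both \eqref{NLW} and the energy
\[
E(u)=\frac1{|\mathbb S^{d-1}|}\int_{B^d}\Big(\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac1q|u|^q\Big)dx .
\]
We ask whether \eqref{NLW} has a flow preserving the Gibbs measure, formally $Z^{-1}e^{-\beta E}\,du\,d(\partial_tu)$.

Near the origin, a typical field has size $\beta^{-1/2}|x|^{-\frac{d-2}2}$, which is invariant under the scaling. Each dyadic shell therefore carries a comparable potential energy, and the total is infinite. For the same reason, the nonlinearity does not become weaker on short time intervals. Moreover, on the time axis there are $2^j$ boxes of size $2^{-j}$ per unit time. One has to expect large fields in some of them, however low the temperature. We show that the flow nevertheless exists and is unique when $\beta$ exceeds a constant depending only on $d$.

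\subsection{Background and earlier results}

\subsubsection{Well-posedness in the energy space}
Global regularity for the defocusing energy-critical equation on Euclidean space is due to Struwe, Grillakis and Shatah--Struwe \cite{St,Gr,SS}. Three-dimensional domains were treated by Burq, Lebeau and Planchon \cite{BLP}. These works use the finiteness of the energy, together with identities of Morawetz type, to exclude concentration.

\subsubsection{Random data below the energy space}
On $\R^3$, Oh and Pocovnicu \cite{OP} proved almost sure global well-posedness of the quintic equation for randomized data in $H^s\times H^{s-1}$, $s>\frac12$. Bringmann \cite{Br1} proved almost sure scattering for randomized radial data, using an interaction flux estimate. In these results the randomization places the linear wave in the critical Strichartz spaces, and the remainder has finite energy. A linear wave with the scale-invariant size described above is not in those spaces.

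\subsubsection{Long-time behavior}
Solutions on the ball do not disperse. An invariant probability measure gives Poincar\'e recurrence, and Bourgain \cite{Bo} showed how to deduce from it bounds on individual trajectories.

\subsection{Probabilistic approaches to the global problem}
Our argument draws on two methods.
\begin{enumerate}
\item {\bfseries Gibbs measures.} For the radial equation on $B^3$ with nonlinearity $|u|^\alpha u$, Burq and Tzvetkov obtained global solutions for $\alpha<2$ and then for $\alpha<3$ \cite{BT1,BT2}; see also \cite{dS}. Bourgain and Bulut \cite{BB} proved convergence of the Galerkin approximations for all $\alpha<4$. This is exactly the range in which the Gibbs measure has a density with respect to the Gaussian one. Related radial problems in infinite volume are treated in \cite{Xu,Br2}.

Oh, Tolomeo, Tzvetkov and Wang \cite{OTTW} study radial Gibbs measures beyond this range. They show in particular that, from the critical power on, the frequency-truncated Gibbs weights tend to zero. Compactness arguments of the kind in \cite{BTT} can produce stationary solutions, but give no uniqueness. Dynamics are known for the singular $\Phi^4_3$ measure under the cubic wave equation \cite{BDNY}, and beyond the probabilistic scaling for the radial cubic Schr\"odinger equation on $B^3$ \cite{BCST}. Both of these equations are energy-subcritical. To our knowledge, no Gibbs flow for \eqref{NLW} has been constructed at any temperature.

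\item {\bfseries Fluctuation-dissipation and the IID limit.} Here one adds damping and noise to the equation, and obtains estimates from their balance in It\^o's formula \cite{Ku,KS}. Sy's inviscid--infinite-dimensional (IID) limit \cite{Sy} combines this with Bourgain's statistical ensembles. We construct our ensemble as in the version of Gueye, Longmou-Moffo and Sy \cite{GLS}. Their key idea is to design the damping so that the dissipation rate of the energy is coercive. The balance then gives large deviation bounds that are uniform in the approximation. They pass the resulting ensembles to the limit through a Skorokhod representation, which requires no absolute continuity.
\end{enumerate}

\subsection{The problem and the main result}
Put $r=|x|$, $v=r^{\frac{d-1}2}u$ and $c_d=\frac{(d-1)(d-3)}4$. For $N\in\{1,2,\dots,\infty\}$ let $r_N=r+\frac1N$. Define $V_N$ by $V_N(0)=V_N'(0)=0$ and $V_N''(x)=(q-1)\min(|x|,N)^{q-2}$, and set
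\[
G_N(r,x)=\frac{c_d\,x^2}{2r_N^2}+\frac{V_N(x)}{r_N^{1+q/2}},\qquad F_N=\partial_xG_N .
\]
We consider
\begin{equation}\label{eqN}
\partial_t^2v-\partial_r^2v+F_N(r,v)=0,\qquad v(t,0)=v(t,1)=0 .
\end{equation}
For $N=\infty$ this is \eqref{NLW}. For finite $N$ it is the same equation on the shell $\frac1N<|x|<1+\frac1N$, with the nonlinearity made globally Lipschitz.

The velocity will be a white noise, so we record its primitive. The phase space is
\[
\X=\{(f,g)\in C([0,1])^2:\ f(0)=f(1)=g(0)=0\},
\]
with the uniform norm. A \emph{solution} is a path $\bv=(v,y)\in C(\R;\X)$ such that \eqref{eqN} and $\partial_tv=\partial_ry$ hold in $\mathcal D'(\R\times(0,1))$. If $N$ is not specified, we mean $N=\infty$.

Let $\gamma$ be the law on $\X$ under which $\sqrt\beta f$ is a Brownian bridge and $\sqrt\beta g$ is an independent Brownian motion. For finite $N$, the Gibbs measure of \eqref{eqN} is
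\[
d\mu_N=Z_N^{-1}e^{-\beta U_N[0,1]}\,d\gamma,\qquad U_N[r_1,r_2]=\int_{r_1}^{r_2}G_N(r,f(r))\,dr .
\]

We prove uniqueness in two senses, one deterministic and one probabilistic. For $z_0=(t_0,r_0)$ let
\[
\Gamma(z_0)=\{(t,r):\ r_0+|t-t_0|\leq r\leq1\}.
\]
Let $\mathcal D_T$ be the family of compact sets $D\subset[-T,T]\times(0,1]$ such that $\Gamma(z)\subset D$ whenever $z\in D$. We write
\[
d\nu=\frac{dt\,dr}{r^2},\qquad Y_N=q\,r_N^{-q/2}\,V_N(v).
\]
Thus $Y_\infty=r^d|u|^q$ is scale invariant, and $Y_\infty d\nu$ is a constant multiple of the Morawetz density $|x|^{-1}|u|^q\,dx\,dt$.

\begin{definition}\label{def}
Let $\kappa=\kappa(d)>0$ be the constant of Proposition \ref{unique}. A solution is \emph{admissible} if, for every $T$,
\begin{equation}\label{adm}
\sup_{|t|\leq T,\ 0<r\leq1}r^{-5/12}|v(t,r)|<\infty
\qquad\text{and}\qquad
\sup_{D\in\mathcal D_T}\int_D(Y_\infty-\kappa)\,d\nu<\infty .
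\end{equation}
A random solution of \eqref{eqN} is \emph{causal} if, for every $\eta\leq\frac12$, the restriction of $v$ to
\[
\Delta_\eta=\{t\geq0,\ r\geq0,\ t+r\leq\eta\}
\]
is measurable with respect to the completed $\sigma$-field generated by $\bv(0)|_{[0,\eta]}$.
\end{definition}

Solutions with bounded energy and finite Morawetz integral on bounded time intervals are admissible. Causality expresses finite speed of propagation. Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq3$. There is $\beta_0=\beta_0(d)$ such that, for every $\beta\geq\beta_0$, the measures $\mu_N$ converge weakly on $\X$ to a probability measure $\mu$, and there is a Borel set $\Sigma\subset\X$ with the following properties.
\begin{enumerate}
\item Each $\bv_0\in\Sigma$ is the initial value of exactly one admissible solution $t\mapsto\phi^t\bv_0$. The maps $\phi^t$ form a measurable group, and $\phi^t\Sigma=\Sigma$.
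\item For $\bv_0\in\Sigma$ and $0<\sigma<\frac12$,
\[
\|\phi^t\bv_0\|_{C^\sigma([0,1])}\leq C(\bv_0,\sigma)\sqrt{\log(2+|t|)},\qquad t\in\R .
\]
\item $\mu(\Sigma)=1$, and $\phi^t$ preserves $\mu$.
\item Let $\phi_N^t$ be the flow of \eqref{eqN}. If random data $\bv_{0,N}$ with laws $\mu_N$ converge in probability to $\bv_0$, then $\phi_N^t\bv_{0,N}\to\phi^t\bv_0$ in probability, locally uniformly in $t$.
\item If $\bv_0$ has law $\mu$, then $\phi^t\bv_0$ is causal. Conversely, every stationary causal solution $\bv$ with marginal law $\mu$ almost surely satisfies $\bv(t)=\phi^t\bv(0)$ for all $t$.
\item The support of $\mu$ is $\X$, and $\mu$ is singular with respect to the Gibbs measure of the linear wave equation.
\end{enumerate}
\end{theorem}

\begin{remark}
Replacing $u$ by $\sqrt\beta u$ gives an equivalent statement at unit temperature, for the nonlinearity $\lambda|u|^{q-2}u$ with $0<\lambda\leq\lambda_0(d)$. By (6), the data can be arbitrarily large. The solutions satisfy \eqref{NLW} in distributions across the origin, without renormalization. We claim no priority for the static statements on $\mu$, for which see also \cite{OTTW}. Their short proofs are included for completeness.

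The case $\beta<\beta_0$ is not settled here. Our compactness estimates still give stationary solutions in that case. We suspect that uniqueness fails at high temperature, but we have no proof of this.
\end{remark}

\begin{remark}
Our balance resembles that of \cite{GLS}, but we add no heat bath, because the equation already contains one. In the advanced time $\eta=t+r$, the incoming wave is a white noise force and the outgoing radiation is a damping. This view of a wave field goes back to Lamb \cite{La}. What we design is a family of weights that make the dissipation rate coercive. The resulting balance is a stochastic form of Shen's weighted inward energy identity \cite{Sh1,Sh2}. Unlike fixed-time estimates, it limits how often large fields can occur in succession, and this is what uniqueness requires.
\end{remark}

\subsection{Organization of the paper}
Section \ref{S2} is deterministic: it proves uniqueness of admissible solutions and a convergence lemma. Section \ref{S3} derives the fluctuation-dissipation estimate. In Section \ref{S4} we construct the measure and the statistical ensemble, and prove Theorem \ref{main}.

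\subsection{General notations}
Throughout, $\beta\geq1$. Note that $2<q\leq6$ and $\frac{q-2}q=\frac2d$. Constants $C$, and those implied by $\lesssim$ and $\approx$, depend only on $d$ unless another dependence is indicated. For $z=(t,r)$ we write $\xi=t-r$ and $\eta=t+r$, and similarly for $z'$ and $z_i$. We put $\Delta=\Delta_{1/2}$.

To a half-open dyadic interval $I\subset\R$ with $|I|\leq\frac12$ we attach the cell
\[
W_I=\{z:\ \eta\in I,\ |I|/2<r\leq|I|\}.
\]
The cells partition $\R\times(0,\frac12]$, and $\nu(W_I)=1$. The cell containing $z$ is denoted by $W(z)$. The space $C(\R;\X)$ carries the topology of locally uniform convergence.

\section{Local theory}\label{S2}
This section has two aims:
\begin{enumerate}
\item to show that \eqref{adm} implies uniqueness;
\item to show that approximate solutions obeying uniform bounds of the same kind converge.
\end{enumerate}

\subsection{Uniqueness}

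\begin{proposition}\label{unique}
There is $\kappa=\kappa(d)>0$ with the following property. Let $\bv$ and $\tilde\bv$ be solutions satisfying \eqref{adm}. If $\bv(0)=\tilde\bv(0)$, then $\bv=\tilde\bv$. If the data agree on $[0,\eta_*]$ for some $\eta_*\leq\frac12$, then $v=\tilde v$ on $\Delta_{\eta_*}$.
\end{proposition}

We will iterate Duhamel's formula indefinitely and apply \eqref{adm} along each chain of interaction points. Two lemmas prepare this. Let $\mathcal C=\{0<r<t<\frac12\}$. For $z,z'\in\mathcal C$, write $z'\prec z$ if $\xi'<\xi$ and $\eta'<\eta$, and set
\[
L=r+r'+|t-t'|,\qquad \Lambda(z,z')=\frac{L^2}{rr'}\geq4,\qquad
\mathcal K(z,z')=\log\Big(1+\frac{rr'}{L\,|\xi-\eta'|}\Big)\mathbf 1_{z'\prec z}.
\]

\begin{lemma}\label{kernel}
Let $s=\frac d{d-2}$. Uniformly in $z\in\mathcal C$,
\[
\sum_I\big\|\mathcal K(z,z')\,\Lambda(z,z')^{1/12}\,(r'/r)^{1/6}\big\|_{L^s(W_I,\,d\nu(z'))}\leq C .
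\]
\end{lemma}

\begin{proof}
Fix a dyadic length and write it as $|I|=xr$. If $z'\prec z$ and $z'\in W_I$, then
\[
\eta'-\xi<2r'\leq2|I|,\qquad L=2r+2r'+\xi-\eta' .
\]

At most six intervals satisfy $\dist(\xi,I)\leq2|I|$. On their cells $L\approx r+r'$, so $\Lambda\approx\max(x,x^{-1})$. Since $rr'/L\leq\min(r,|I|)$ and $s>1$,
\[
\int_{W_I}\mathcal K^s\,d\nu\leq\frac1{|I|}\int_\R\log^s\Big(1+\frac{\min(r,|I|)}{|\tau|}\Big)d\tau\lesssim\min(1,x^{-1}).
\]
As $s\leq3$, these cells contribute at most $C\min(x,x^{-1})^{1/12}$.

The remaining intervals that contribute lie to the left of $\xi$. For each integer $m\geq2$ there is one with $m|I|<\dist(\xi,I)\leq(m+1)|I|$. On its cell,
\[
L\approx r(1+mx),\qquad \mathcal K\lesssim\frac1{m(1+mx)},\qquad \Lambda\approx\frac{(1+mx)^2}x .
\]
These cells contribute at most
\[
Cx^{1/12}\sum_{m\geq2}m^{-1}(1+mx)^{-5/6}\lesssim\min(x,x^{-1})^{1/24}.
\]
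Both bounds are summable, since $x$ runs through a geometric progression of ratio $2$.
\end{proof}

\begin{lemma}\label{chain}
For any $z_0,\dots,z_n\in\mathcal C$ there is $D\in\mathcal D_3$ which contains $W(z_1),\dots,W(z_n)$ and satisfies
\[
\nu(D)\leq\nu(\Gamma(z_0))+14\sum_{i=1}^n\log\Lambda(z_{i-1},z_i).
\]
\end{lemma}

\begin{proof}
Let $\Gamma^*(z)=\bigcup_{|\tau-t|\leq3r}\Gamma(\tau,r/2)$. This set contains $W(z)$ and $\Gamma(z)$. The sections of $\Gamma^*(z)\setminus\Gamma(z)$ at fixed radius have length at most $7r$, so its $\nu$-measure is at most $14$.

The section of $\Gamma(z')\setminus\Gamma(z)$ at radius $R\geq r'$ has length at most $2\min(R,L)$. Its $\nu$-measure is therefore at most $2+2\log(L/r')$. Since $\Lambda\geq\max(4,L/r')$, we get
\[
\nu(\Gamma^*(z')\setminus\Gamma(z))\leq14\log\Lambda(z,z').
\]
Take $D=\Gamma(z_0)\cup\bigcup_{i=1}^n\Gamma^*(z_i)$.
\end{proof}

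\begin{proof}[Proof of Proposition \ref{unique}]
Assume that the data coincide, and put $w=v-\tilde v$. The conditions \eqref{adm} are invariant under time translation and reversal, and $v$ determines $y$. It is therefore enough to show that $w=0$ for $0\leq t\leq\frac12$.

\emph{Step 1: outside the cone.} On $\{t\geq0,\ r\geq t+\delta\}$, $w$ solves a one-dimensional linear wave equation with bounded potential, zero data and a Dirichlet condition at $r=1$. It vanishes there by d'Alembert's formula and Gronwall's lemma. Thus $w=0$ for $r\geq t\geq0$.

\emph{Step 2: an integral inequality.} Let $Y$ be the sum of the functions $Y_\infty$ of the two solutions, and let
\[
\Psi=r^{-1-q/2}\big(|\tilde v|^{q-2}\tilde v-|v|^{q-2}v\big).
\]
By \eqref{adm} and the mean value theorem,
\begin{equation}\label{source}
\Psi=O(r^{-23/12}),\qquad |\Psi|\leq(q-1)\,r^{-2}\,Y^{2/d}|w| .
\end{equation}
Extend $w$ and $\Psi$ by zero outside $\mathcal C$. On $(-\infty,\frac12)\times\R^d$ we then have
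\[
(\partial_t^2-\Delta_x)\big(r^{-\frac{d-1}2}w\big)=r^{-\frac{d-1}2}\Psi .
\]
This holds across $x=0$. Indeed, the right side is integrable, and cutting off a test function at $|x|\approx\delta$ produces commutator terms of size $O(\delta^{\frac5{12}+\frac{d-3}2})$.

Hence $r^{-\frac{d-1}2}w$ is the convolution of the right side with the forward fundamental solution. For radial sources this convolution takes the following classical form (see \cite{CT} or \cite[Chapter 8, \S8]{Ta}):
\[
w(z)=\int_{z'\prec z}S(z,z')\Psi(z')\,dt'dr',\qquad
S=\begin{cases}\frac12\mathsf P_b(\zeta),&-1<\zeta<1,\\[2pt] -\frac{\sin\pi b}\pi\,\mathsf Q_b(-\zeta),&\zeta<-1 .\end{cases}
\]
Here $b=\frac{d-3}2$, $\zeta=\frac{r^2+r'^2-(t-t')^2}{2rr'}$, and $\mathsf P_b,\mathsf Q_b$ are the Legendre functions. In the respective ranges they satisfy
\[
|\mathsf P_b(\zeta)|\lesssim1+|\log(1+\zeta)|,\qquad
0\leq\mathsf Q_b(-\zeta)\leq\mathsf Q_0(-\zeta)=\tfrac12\log\big(1+\tfrac2{|1+\zeta|}\big).
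\]
Since $1+\zeta=L(\eta'-\xi)/(2rr')$, we have $|S|\lesssim\mathcal K$. Also $\int\mathcal K\,dt'\lesssim r'\log(2/r')$, so $\mathcal K\,r'^{-23/12}$ is integrable, uniformly in $z$. By dominated convergence, the formula extends from smooth sources supported in $r'>0$ to $\Psi$. We conclude from \eqref{source} that
\begin{equation}\label{intineq}
|w(z)|\leq C_1\int\mathcal K(z,z')\,Y(z')^{2/d}\,|w(z')|\,d\nu(z'),\qquad z\in\mathcal C .
\end{equation}

\emph{Step 3: iteration.} Let $dM=Yd\nu$. For $z'\prec z$ put
\[
A(z,z')=\{z''\in W(z'):\ \eta'<\eta''<\eta\}.
\]
Let $\theta\geq1$, and fix $z$ and a cell $W_I$. The quantity $M(A(z,z'))$ is the continuous distribution function of $M|_{W_I}$ in the variable $\eta'$, counted downwards from $\eta$. Therefore
\[
\int_{W_I\cap\{\eta'<\eta\}}e^{-\frac d2\theta M(A(z,z'))}\,dM(z')\leq\int_0^\infty e^{-\frac d2\theta m}\,dm\leq\frac1\theta .
\]
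Apply H\"older's inequality on each cell with exponents $\frac d2$ and $\frac d{d-2}$, and sum using Lemma \ref{kernel}. This gives
\begin{equation}\label{onestep}
C_1\int\mathcal K\,\Lambda^{1/12}\,(r'/r)^{1/6}\,Y(z')^{2/d}\,e^{-\theta M(A(z,z'))}\,d\nu(z')\leq C\theta^{-2/d}.
\end{equation}
Choose $\theta=\theta(d)$ so that the right side is at most $\frac12$, and define $\kappa$ by $28\kappa\theta=\frac1{12}$.

Fix $z_0\in\mathcal C$ and consider a chain $z_n\prec\dots\prec z_0$. The sets $A(z_{i-1},z_i)$ are disjoint, and they lie in the set $D$ of Lemma \ref{chain}. By \eqref{adm}, $M(D)\leq K+2\kappa\nu(D)$, with $K$ independent of the chain. Hence
\begin{equation}\label{insert}
1\leq e^{\theta K+2\theta\kappa\nu(\Gamma(z_0))}\prod_{i=1}^n\Lambda(z_{i-1},z_i)^{1/12}\,e^{-\theta M(A(z_{i-1},z_i))}.
\end{equation}
Iterate \eqref{intineq} $n$ times and insert \eqref{insert} in the integrand. By \eqref{adm}, $|w(z_n)|$ is at most a fixed multiple of $r_n^{1/6}=r_0^{1/6}\prod_i(r_i/r_{i-1})^{1/6}$. Now integrate successively in $z_n,\dots,z_1$, using \eqref{onestep} each time. We obtain $|w(z_0)|\leq C(z_0,v,\tilde v)\,2^{-n}$ for all $n$, so $w(z_0)=0$.

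For the last assertion, run the same three steps in $\{\eta<\eta_*\}$. This set contains the past of each of its points.
\end{proof}

\subsection{Deterministic tools for the globalization}
Let $N<\infty$. Extend $v$ and $\Phi=F_N(r,v)$ as odd $2$-periodic functions of $r$, and $y$ as an even one. Then $v$ and $y$ are the odd and even parts of $\psi=v+y$, and Duhamel's formula for \eqref{eqN} reads
\begin{equation}\label{duhamel}
\psi(t,r)=\psi(0,t+r)-\psi(0,t)-\int_0^t\int_{t-s}^{t-s+r}\Phi(s,x)\,dx\,ds .
\end{equation}
Since $F_N$ is globally Lipschitz in $v$, Picard iteration gives a continuous global flow $\phi_N^t$ on $\X$. By oddness, the formula for $v$ at a point of $\Delta_\eta$ involves only the data on $[0,\eta]$ and the values of $\Phi$ on $\Delta_\eta$. Hence these solutions are causal.

We measure their size by
\[
K_{N,T}(\bv)=\|\bv\|_{C^{5/12}([-T,T]\times[0,1])}+\sup_{D\in\mathcal D_T}\Big(\int_D\frac{Y_N}{r_N^2}\,dt\,dr-\kappa\,\nu(D)\Big).
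\]
The supremum is nonnegative, because $\mathcal D_T$ contains the empty set.

\begin{lemma}[Convergence lemma]\label{conv}
Let $N_k\to\infty$, and let $\bv_k$ solve \eqref{eqN} with $N=N_k$. Suppose that $\bv_k(0)\to\bv_0$ in $\X$, and that $\sup_kK_{N_k,T}(\bv_k)<\infty$ for every $T$. Then there is an admissible solution $\bv$ with data $\bv_0$, and $\bv_k\to\bv$ in $C(\R;\X)$.
\end{lemma}

\begin{proof}
The sequence is precompact by the Arzel\`a--Ascoli theorem. Along a convergent subsequence, $F_{N_k}(r,v_k)$ and $Y_{N_k}r_{N_k}^{-2}$ converge uniformly on compact subsets of $\{r>0\}$. The limit is therefore a solution, and it satisfies \eqref{adm}. By Proposition \ref{unique}, it does not depend on the subsequence.
\end{proof}

\section{The dissipation model and a priori estimates}\label{S3}

\subsection{Some correlation inequalities}
We use three known results.
\begin{itemize}
\item \emph{Anderson} \cite{An}. A centered Gaussian measure of a symmetric convex set does not increase when the set is translated.
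\item \emph{Harg\'e} \cite{Ha}. Suppose that a probability measure on $\R^n$ has an even log-concave density with respect to a centered Gaussian measure. Then the mean of any nonnegative convex function is at most its Gaussian mean.
\item \emph{Griffiths--Ginibre} \cite[\S12]{Si}. Consider a probability measure proportional to $e^{\sum_{i<j}J_{ij}x_ix_j}\prod_i\lambda_i(dx_i)$, with $J_{ij}\geq0$ and each $\lambda_i$ even. Consider products $\prod_i\varphi_i(x_i)$ in which each $\varphi_i$ is even or odd, and is nonnegative and nondecreasing on $[0,\infty)$. Any two such square-integrable products have nonnegative covariance.
\end{itemize}
They extend to the path measures used below. For this, replace $U_N$ by Riemann sums, so that the weights converge boundedly. The finite-dimensional marginals of the Brownian bridge have the form required in the third result.

\begin{lemma}\label{static}
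Uniformly in $N<\infty$, for $m\geq1$, $\sigma<\frac12$ and $0<r_1<r_2\leq1$,
\begin{gather}
\|f(r)-f(r')\|_{L^m(\mu_N)}+\|g(r)-g(r')\|_{L^m(\mu_N)}\leq C_m|r-r'|^{1/2},\qquad
\E_{\mu_N}e^{c_\sigma\|(f,g)\|_{C^\sigma}^2}\leq C_\sigma,\label{gauss}\\
\E_{\mu_N}e^{\beta U_N[r_1,r_2]}\leq(r_2/r_1)^C .\label{pot}
\end{gather}
\end{lemma}

\begin{proof}
The functional $U_N$ is even and convex. Thus \eqref{gauss} follows from Harg\'e's inequality and Fernique's theorem.

Let $\mu'$ be defined like $\mu_N$, with the potential removed on $[r_1,r_2]$, and write $U=U_N[r_1,r_2]$. By the inequalities of Jensen and Harg\'e,
\[
\E_{\mu_N}e^{\beta U}=\big(\E_{\mu'}e^{-\beta U}\big)^{-1}\leq e^{\beta\E_{\mu'}U}\leq e^{\beta\E_\gamma U}.
\]
Finally $\beta\,\E_\gamma G_N(r,f(r))\leq C/r$, because $f(r)$ has variance at most $r/\beta$.
\end{proof}

\subsection{The dissipation model and its dissipation rate}
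Let $N\leq\infty$, and let $v$ solve \eqref{eqN} with data $(f,g)$. On $\Delta$ we use the coordinates $(\eta,r)$, with $0\leq r\leq\eta\leq\frac12$. Put $\psi_0=f+g$ and
\[
h(\eta,r)=\int_r^\eta F_N\big(x,v(\eta-x,x)\big)\,dx .
\]
Integrating $(\partial_t-\partial_r)(\partial_t+\partial_r)v=-F_N$ between two incoming rays shows that, along each outgoing ray $\xi=\text{const}$ and for $r>0$,
\begin{equation}\label{sde}
dv=-\tfrac12h\,d\eta+\tfrac12\,d\psi_0(\eta).
\end{equation}
This is our damped-driven equation, with $\eta$ as time.

Let $\rho:[0,\frac12]\to(0,\infty)$ be deterministic, continuous and piecewise affine, with $|\rho'|\leq\frac12$. We introduce a weight, a weighted potential energy and a dissipation rate:
\[
a(\eta,r)=\Big(\frac{r_N}{r_N+\rho(\eta)}\Big)^2,\qquad
\mathcal G_\rho(\eta)=\int_0^\eta a\,G_N(r,v)\,dr,\qquad
\mathcal E_\rho(\eta)=\int_0^\eta\frac{Y_N}{(r_N+\rho(\eta))^2}\,dr .
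\]
The weight suppresses the scales below $\rho(\eta)$. It is chosen so that
\begin{equation}\label{weight}
0\leq a\leq1,\qquad \partial_ra\geq0,\qquad
(2\partial_\eta+\partial_r)a=\Big(\frac2{r_N}-\frac{2(1+2\rho')}{r_N+\rho}\Big)a\leq\frac{2a}{r_N}.
\end{equation}
These properties are matched with the following two, which follow directly from the definition of $G_N$:
\begin{equation}\label{coercive}
r_N\,\partial_rG_N+2G_N=-\frac{Y_N}{d\,r_N},\qquad
r_N^2\,\partial_x^2G_N\leq c_d+(q-1)Y_N^{2/d}.
\end{equation}
For the second one, use $qV_N(x)\geq\min(|x|,N)^q$.

Let $0<\eta_0<\frac12$. A law $\Q$ for $(f,g)|_{[0,1/2]}$ is called \emph{free after $\eta_0$} if the increments of $\sqrt\beta(f,g)$ after $\eta_0$ form a standard planar Brownian motion independent of $(f,g)|_{[0,\eta_0]}$.

\begin{proposition}\label{balance}
Let $\Q$ be free after $\eta_0$. Let $v$ be a causal solution of \eqref{eqN} on $\Delta$, with data of law $\Q$. Assume that $H=\sup_\Delta r^{-5/12}|v|$ is almost surely finite. Then, with $C$ independent of $N,\beta,\eta_0$ and $\rho$,
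\[
\E_\Q\exp\Big(\frac\beta{4d}\int_{\eta_0}^{1/2}\mathcal E_\rho\,d\eta-\beta\,\mathcal G_\rho(\eta_0)-\beta\,U_N[\eta_0,\tfrac12]\Big)\leq\exp\Big(C\int_0^{1/2}\frac{d\eta}{\rho}\Big).
\]
\end{proposition}

\begin{proof}
For $\eta\geq\eta_0$, the process $\psi_0$ has Brownian increments, with $d\langle\psi_0\rangle=\frac2\beta d\eta$. By causality, \eqref{sde} is an It\^o equation. Along an outgoing ray $dr=\frac12d\eta$, so It\^o's formula gives
\[
2\,d(aG_N)=\Big[G_N\,(2\partial_\eta+\partial_r)a+a\,\partial_rG_N-aF_Nh+\frac a{2\beta}\partial_x^2G_N\Big]d\eta+aF_N\,d\psi_0 .
\]
By \eqref{weight} and \eqref{coercive}, the first two terms in the bracket add up to at most $-\frac1dY_N(r_N+\rho)^{-2}$. Since $\frac2d<1$ and $\beta\geq1$, Young's inequality bounds the It\^o correction by
\[
\frac a{2\beta}\partial_x^2G_N\leq\Big(\frac{Y_N}{2d}+\frac C\beta\Big)\frac1{(r_N+\rho)^2}.
\]

Integrate from $\eta=\max(|\xi|,\eta_0)$ to $\eta=\frac12$, and then over $|\xi|<\frac12$ against $\frac12d\xi$. The rays with $\xi>\eta_0$ start on the axis, where $aG_N=0$. Those with $\xi<-\eta_0$ start at $t=0$, and their initial values contribute at most $U_N[\eta_0,\frac12]$. Put $k(\eta)=\int_0^\eta aF_N\,dr$. Dropping $\mathcal G_\rho(\frac12)\geq0$, we obtain
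\begin{equation}\label{ito}
\frac1{2d}\int_{\eta_0}^{1/2}\mathcal E_\rho\,d\eta\leq2\mathcal G_\rho(\eta_0)+U_N[\eta_0,\tfrac12]+\frac C\beta\int_0^{1/2}\frac{d\eta}\rho+\int_{\eta_0}^{1/2}k\,d\psi_0-\int_{\eta_0}^{1/2}\!\!\int_0^\eta aF_Nh\,dr\,d\eta .
\end{equation}

We justify these operations. For finite $N$, all the integrands are almost surely bounded. For $N=\infty$, the condition $H<\infty$ gives
\[
aF_N=O(1),\qquad h=O(r^{-11/12}),\qquad r^{-1}aG_N+a\,\partial_x^2G_N=O(r^{-1/2}).
\]
In both cases It\^o's formula extends to the axis and the drift is absolutely integrable. The stochastic Fubini theorem \cite{Ve} requires that $\int(\int|aF_N|^2d\eta)^{1/2}d\xi<\infty$ almost surely, and this holds too.

The last term of \eqref{ito} controls the quadratic variation of the martingale. Indeed, $F_N=-\partial_rh$ and $h(\eta,\eta)=0$. Let $\pi_\eta=a(\eta,0)\delta_0+\partial_ra\,dr$, which is a positive measure on $[0,\eta]$ of mass at most $1$. Integration by parts and the Cauchy--Schwarz inequality give
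\[
k=\int h\,d\pi_\eta,\qquad \int_0^\eta aF_Nh\,dr=\frac12\int h^2\,d\pi_\eta\geq\frac{k^2}2 .
\]
For $N=\infty$ there is no boundary term at $r=0$, because $ah^2\to0$.

Multiply \eqref{ito} by $\beta/2$ and exponentiate. The process
\[
\exp\Big(\frac\beta2\int_{\eta_0}^\eta k\,d\psi_0-\frac\beta4\int_{\eta_0}^\eta k^2\,d\eta'\Big)
\]
is a positive local martingale starting from $1$. Its mean is at most $1$, which proves the estimate.
\end{proof}

\section{Passage to the limit and globalization}\label{S4}
The remaining argument has four steps.
\begin{itemize}
\item Step 1: We prove that $\mu_N$ is invariant and converges, and we estimate stationary solutions.
\item Step 2: We apply Proposition \ref{balance} to many weights at once and bound $K_{N,T}$ uniformly in $N$.
\item Step 3: We build the statistical ensemble and the flow.
\item Step 4: We establish the remaining properties of $\Sigma$ and $\mu$.
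\end{itemize}

\subsection{Estimates on the stationary measures}

\begin{proposition}\label{measure}
For finite $N$, the flow $\phi_N^t$ preserves $\mu_N$. The measures $\mu_N$ converge weakly on $\X$ to a probability measure $\mu=\mu_\infty$.
\end{proposition}

\begin{proof}
Embed $\X$ in $L^2\times H^{-1}$ by $(f,g)\mapsto(f,g')$. Let $\Pi_n$ be the projection on the first $n$ sine modes, and replace the nonlinearity by $\Pi_nF_N(r,\Pi_nv)$. The resulting flow preserves $\gamma$ weighted by $\exp(-\beta\int_0^1G_N(r,\Pi_nf)\,dr)$. This follows from Liouville's theorem and energy conservation for the low modes, and from rotation invariance for the high modes.

Since $F_N$ is globally Lipschitz, Gronwall's lemma shows that these flows converge pointwise to $\phi_N^t$ in $L^2\times H^{-1}$ as $n\to\infty$. The weights converge boundedly. Dominated convergence gives the invariance of $\mu_N$.

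By \eqref{gauss}, the sequence $(\mu_N)$ is tight. Under each $\mu_N$, the component $g$ has the same law and is independent of $f$. Let $\delta G=G_{N+1}-G_N$. As a function of $x$ it is even, convex and zero at $0$. Consider the Gibbs measure with potential $G_N+\tau\,\delta G$, $0\leq\tau\leq1$. For any points $s_1,\dots,s_n\in(0,1)$, the Griffiths--Ginibre inequality gives
\[
\frac d{d\tau}\,\E\prod_if(s_i)=-\beta\int_0^1\operatorname{Cov}\Big(\prod_if(s_i),\,\delta G(r,f(r))\Big)dr\leq0 .
\]
Thus every mixed moment is monotone in $N$. By \eqref{gauss}, these moments converge to the moments of any limit point, and they determine it. The limit point is therefore unique.
\end{proof}

The next lemma allows us to use Proposition \ref{balance} under the Gibbs measure, at a cost that is polynomial in $1/\eta_0$.

\begin{lemma}\label{compare}
Let $N\leq\infty$ and $0<\eta_0<\frac12$. There is a law $\Q_N$, free after $\eta_0$, with respect to which the $\mu_N$-law of $(f,g)|_{[0,1/2]}$ has a strictly positive density bounded by
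\[
\sqrt2\,\eta_0^{-C}\,e^{-\beta U_N[\eta_0,1/2]} .
\]
\end{lemma}

\begin{proof}
Let $\mathbb W$ be the law under which $\sqrt\beta(f,g)$ is a planar Brownian motion on $[0,\frac12]$. For finite $N$, put $d\Q_N=(Z_N')^{-1}e^{-\beta U_N[0,\eta_0]}d\mathbb W$. By the Markov property of the bridge, the density in question equals
\begin{equation}\label{density}
\frac{Z_N'}{Z_N}\,e^{-\beta U_N[\eta_0,1/2]}\,\omega_N\big(f(\tfrac12)\big),\qquad
\omega_N(x)=\sqrt2\,e^{-\beta x^2}\,\E_\gamma\big[e^{-\beta U_N[1/2,1]}\,\big|\,f(\tfrac12)=x\big].
\end{equation}
Clearly $0<\omega_N\leq\sqrt2$. A Brownian motion is a bridge plus an independent linear function. Hence Anderson's inequality gives $Z_N'\leq\E_\gamma e^{-\beta U_N[0,\eta_0]}$. By \eqref{pot},
\[
Z_N'/Z_N\leq\E_{\mu_N}e^{\beta U_N[\eta_0,1]}\leq\eta_0^{-C}.
\]

The laws $\Q_N$ are tight by Harg\'e's inequality. Take a subsequence along which $\Q_N\to\Q_\infty$ and $Z_N'/Z_N$ converges. The law $\Q_\infty$ is free after $\eta_0$. The functions \eqref{density} are continuous, uniformly bounded, and converge uniformly on bounded sets. Their limit is therefore the density for $N=\infty$. The limiting constant is nonzero because $\mu$ has mass one.
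\end{proof}

\begin{lemma}\label{holder}
Let $\bv$ be a stationary solution of \eqref{eqN} with marginal law $\mu_N$. If $N<\infty$, then for $\sigma<\frac12$ and $m\geq1$,
\begin{equation}\label{spacetime}
\E\|\bv\|^m_{C^\sigma([0,1]\times[0,1])}\leq C_{m,\sigma}.
\end{equation}
If $N=\infty$, then the first condition in \eqref{adm} holds almost surely.
\end{lemma}

\begin{proof}
Write $\|\cdot\|_m$ for the $L^m$ norm on the probability space. Increments in $r$ are controlled by \eqref{gauss}. The same bound gives $\|F_N(r,v(t,r))\|_m\leq C_mr^{-3/2}$. By stationarity and Kolmogorov's criterion, it suffices to bound the increments between times $0$ and $t\leq1$ by $C_mt^{1/2}$.

Let $N<\infty$. The primitive $x\mapsto\int_1^x\Phi(s,\cdot)$ is $2$-periodic, and its norm is at most $C_m\dist(x,2\mathbb Z)^{-1/2}$. The integral of this bound over any interval of length $t$ is $O(t^{1/2})$. Hence \eqref{duhamel} gives $\|\psi(t,r)-\psi(0,r)\|_m\leq C_mt^{1/2}$.

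Let $N=\infty$. We only need to treat $v$ on $r\leq\frac12$. If $t\leq r/2$, d'Alembert's formula on the triangle with base $[r-t,r+t]$ gives
\[
\|v(t,r)-v(0,r)\|_m\leq C_m(t^{1/2}+t^2r^{-3/2})\leq C_mt^{1/2}.
\]
If $t>r/2$, each of $v(t,r)$ and $v(0,r)$ has norm at most $C_mr^{1/2}\leq C_mt^{1/2}$.
\end{proof}

\subsection{Uniform control of the approximate dynamics}

\begin{proposition}\label{control}
There is $\beta_0=\beta_0(d)$ such that the following hold for $\beta\geq\beta_0$.
\begin{enumerate}
\item[(a)] For all integers $i,T\geq1$ there is $R_{i,T}<\infty$ such that
\[
\sup_{N<\infty}\mu_N\big\{\bv_0:\ K_{N,T}(\phi_N^{\,\cdot}\bv_0)>R_{i,T}\big\}\leq2^{-i-T}.
\]
\item[(b)] Every stationary causal solution with marginal law $\mu$ is almost surely admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat both cases together. Let $N\leq\infty$, and let $\bv$ be a stationary causal solution of \eqref{eqN} with marginal law $\mu_N$. By Lemma \ref{holder}, $H<\infty$ almost surely. The two laws in Lemma \ref{compare} are equivalent, so $v|_\Delta$ is also a causal solution under $\Q_N$. Proposition \ref{balance} then gives, for all $\eta_0$ and $\rho$,
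\begin{equation}\label{ld}
\E\exp\Big(\frac\beta{4d}\int_{\eta_0}^{1/2}\mathcal E_\rho\,d\eta-\beta\,\mathcal G_\rho(\eta_0)\Big)\leq\sqrt2\,\eta_0^{-C}\exp\Big(C\int_0^{1/2}\frac{d\eta}\rho\Big).
\end{equation}
We combine this bound with a counting argument of Peierls type.

\emph{Trees and their weights.} A \emph{tree} is a finite nonempty family $\mathcal T$ of dyadic subintervals of $[0,\frac12)$ which contains the parent of each of its members other than $[0,\frac12)$. There are at most $4^n$ trees with $n$ members. For such a tree take
\[
\rho(\eta)=\min_{I\in\mathcal T}\big(|I|+\tfrac12\dist(\eta,I)\big),\qquad \eta_0=4^{-n}.
\]
Then $|\rho'|\leq\frac12$ and $2^{-n}\leq\rho\leq\frac12$. We need three facts.

First, $\int_0^{1/2}\rho^{-1}d\eta\leq9n$. To see this, let $I$ attain the minimum at $\eta$, and let $J\in\mathcal T$ be the largest interval containing $I$ with $|J|\leq\rho(\eta)$. Then $|J|>\rho(\eta)/2$ and $\dist(\eta,J)\leq2\rho(\eta)\leq4|J|$. Hence
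\[
\frac1{\rho(\eta)}\leq\sum_{J\in\mathcal T}\frac1{|J|}\mathbf 1_{\dist(\eta,J)\leq4|J|},
\]
and we integrate.

Second, $|v|\leq Hr^{5/12}$ and $q\leq6$ imply $r_N^2G_N\lesssim1+H^6$. Therefore
\[
\mathcal G_\rho(\eta_0)\lesssim4^n\eta_0(1+H^6)=1+H^6 .
\]

Third, on $W_I\cap\Delta$ with $I\in\mathcal T$ we have $\rho\leq|I|<2r$ and $\eta\geq r>2^{-n-1}\geq\eta_0$. Hence
\[
\sum_{I\in\mathcal T}\int_{W_I\cap\Delta}\frac{Y_N}{r_N^2}\,dt\,dr\leq9\int_{\eta_0}^{1/2}\mathcal E_\rho\,d\eta .
\]

By the first fact, the right side of \eqref{ld} is at most $e^{C_2n}$. For $\lambda>0$, Markov's inequality shows that the exponent on the left exceeds $(C_2+3)n+\lambda$ with probability at most $e^{-3n-\lambda}$. We sum over all trees, using $\sum_{n\geq1}(4e^{-3})^n<1$. Outside an event of probability at most $e^{-\lambda}$, every tree then satisfies
\begin{equation}\label{trees}
\sum_{I\in\mathcal T}\int_{W_I\cap\Delta}\frac{Y_N}{r_N^2}\,dt\,dr\leq C(1+H^6+\lambda)+\frac C\beta\,\#\mathcal T .
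\end{equation}

\emph{From trees to the sets $D$.} Let $D\in\mathcal D_T$, and let $\mathcal T$ consist of the dyadic $I\subset[0,\frac12)$ for which $W_I$ meets $D$. This family is finite. If $(t,r)\in W_I\cap D$ and $|I|<\frac12$, then $(t-r,2r)$ lies in $D$ and in the cell of the parent of $I$. So $\mathcal T$ is a tree or is empty.

For $I\in\mathcal T$ choose $z_I\in W_I\cap D$. The triangle $\Gamma(z_I)\cap\{r\leq2r_I\}$ lies in $D\cap\{|t|\leq1\}$ and has $\nu$-measure $2\log2-1$. Its points satisfy $r\approx|I|$ and $\dist(\eta,I)\leq2|I|$, so these triangles have bounded overlap. Thus $\#\mathcal T\lesssim\nu(D\cap\{|t|\leq1\})$, and \eqref{trees} gives
\begin{equation}\label{oneDelta}
\int_{D\cap\Delta}\frac{Y_N}{r_N^2}\,dt\,dr\leq C(1+H^6+\lambda)+\frac C\beta\,\nu\big(D\cap\{|t|\leq1\}\big)
\end{equation}
for all $D$ simultaneously.

\emph{Translation in time.} The triangles $\Delta+(j/4,0)$, $j\in\mathbb Z$, cover $\R\times(0,\frac14]$. By stationarity, the analogue of \eqref{oneDelta} holds for each of them. Only $O(T)$ of them meet $\{|t|\leq T\}$, and the slabs $\{|t-j/4|\leq1\}$ have bounded overlap. On $r\geq\frac14$ we simply use $Y_Nr_N^{-2}\lesssim|v|^q$.

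Put $H_T=\sup_{|t|\leq T+1,\,r>0}r^{-5/12}|v|$. Outside an event of probability at most $CTe^{-\lambda}$, we obtain
\[
\int_D\frac{Y_N}{r_N^2}\,dt\,dr\leq CT(1+H_T^6+\lambda)+\frac{C_3}\beta\,\nu(D)\qquad\text{for all }D\in\mathcal D_T,
\]
where $C_3$ depends only on $d$. Set $\beta_0=\max(1,C_3/\kappa)$. Both assertions now follow from Lemma \ref{holder}, on taking $\lambda$ large.
\end{proof}

This choice of $\beta_0$ is the only place where low temperature is needed. We assume $\beta\geq\beta_0$ from now on.

\subsection{The statistical ensemble}
Following \cite{Bo,BT2}, in the form given in \cite{GLS}, we set
\begin{align*}
\Sigma_N^i&=\{\bv_0\in\X:\ K_{N,T}(\phi_N^{\,\cdot}\bv_0)\leq R_{i,T}\text{ for all integers }T\geq1\},\\
\Sigma^i&=\{\bv_0\in\X:\ \bv_0=\lim_k\bv_{0,k}\text{ for some }N_k\to\infty\text{ and }\bv_{0,k}\in\Sigma^i_{N_k}\}.
\end{align*}
These sets are closed, and $\mu_N(\Sigma_N^i)\geq1-2^{-i}$ by Proposition \ref{control}.

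Let $\Sigma_*$ be the set of initial values of admissible solutions. The solutions form a closed subset of $C(\R;\X)$, and the quantities in \eqref{adm} are lower semicontinuous. So the admissible solutions form a Borel set, which is invariant under time translation. On this set, evaluation at $t=0$ is continuous, and it is injective by Proposition \ref{unique}. By the Lusin--Souslin theorem, $\Sigma_*$ is Borel, and so is the inverse map $\bv_0\mapsto\phi^{\,\cdot}\bv_0$. Uniqueness also gives $\phi^{t+s}=\phi^t\phi^s$ and $\phi^t\Sigma_*=\Sigma_*$.

\begin{proposition}\label{ensemble}
We have $\mu(\Sigma_*)=1$, assertion (4) of Theorem \ref{main} holds, and $\phi^t$ preserves $\mu$.
\end{proposition}

\begin{proof}
For the first claim we use the argument of \cite{GLS}. By Skorokhod's theorem, there are random variables $\bv_{0,N}$ with laws $\mu_N$ converging almost surely to a variable $\bv_0$ with law $\mu$. If $\bv_{0,N}\in\Sigma_N^i$ for infinitely many $N$, then $\bv_0\in\Sigma^i$. Fatou's lemma gives
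\[
\mu(\Sigma^i)\geq\limsup_N\mu_N(\Sigma_N^i)\geq1-2^{-i}.
\]
By Lemma \ref{conv}, $\Sigma^i\subset\Sigma_*$ for every $i$. Hence $\mu(\Sigma_*)=1$.

To prove (4), we may pass to subsequences and assume that the data converge almost surely. Let $\mathrm d$ be a metric for $C(\R;\X)$. For almost every outcome, apply Lemma \ref{conv} along those $N$ for which $\bv_{0,N}\in\Sigma_N^i$. This shows that
\[
\mathrm d\big(\phi_N^{\,\cdot}\bv_{0,N},\phi^{\,\cdot}\bv_0\big)\,\mathbf 1_{\Sigma_N^i}(\bv_{0,N})\longrightarrow0\qquad\text{almost surely}.
\]
The indicator vanishes with probability at most $2^{-i}$, and $i$ is arbitrary. This proves (4).

Finally, $\phi_N^t\bv_{0,N}$ has law $\mu_N$. Its limit $\phi^t\bv_0$ therefore has law $\mu$.
\end{proof}

\subsection{Remaining properties of $\Sigma$ and $\mu$}

\begin{proof}[End of the proof of Theorem \ref{main}]
\emph{Assertions (1)--(3).} Let $\bv(t)=\phi^t\bv_0$, where $\bv_0$ has law $\mu$. By Fatou's lemma, \eqref{gauss} and \eqref{spacetime} hold for this stationary process. Fix $\sigma<\sigma'<\frac12$. By the Borel--Cantelli lemma, there is an almost surely finite $R$ such that, for all $n\in\mathbb Z$ and all integers $j\geq0$,
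\[
\|\bv\|_{C^{\sigma'}([n,n+1]\times[0,1])}\leq R(1+|n|)^{\sigma'-\sigma},\qquad
\|\bv(\pm\sqrt j)\|_{C^\sigma}\leq R\sqrt{\log(2+j)} .
\]
Each $t\in[n,n+1]$ is within $C(1+|n|)^{-1}$ of a time $t'=\pm\sqrt j$ in the same interval. By interpolation,
\[
\|\bv(t)-\bv(t')\|_{C^\sigma}\lesssim|t-t'|^{\sigma'-\sigma}\,\|\bv\|_{C^{\sigma'}([n,n+1]\times[0,1])}\lesssim R .
\]
So the bound in (2) holds almost surely. Let $\Sigma$ be the set of $\bv_0\in\Sigma_*$ for which it holds for every rational $\sigma\in(0,\frac12)$. This set is Borel, is invariant under $\phi^t$, and has full measure. Together with Proposition \ref{ensemble}, this proves (1)--(4).

\emph{Assertion (5).} By the last part of Proposition \ref{unique}, the Borel map $\bv_0\mapsto v|_{\Delta_\eta}$ on $\Sigma$ depends only on $\bv_0|_{[0,\eta]}$. Since analytic sets are universally measurable, it is measurable for the completed $\sigma$-field of this restriction. Thus the flow is causal. The converse follows from Proposition \ref{control}(b) and Proposition \ref{unique}.

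\emph{Assertion (6).} Let $\chi\in C_c^\infty(0,1)$, and put
\[
J_N(f)=\exp\Big(-\beta\int_0^1\big[\tfrac12(\chi')^2-f\chi''+G_N(r,f+\chi)-G_N(r,f)\big]dr\Big).
\]
Let $\Theta$ be a bounded continuous function of $f$ with bounded support. The Cameron--Martin formula gives
\[
\int\Theta(f-\chi)\,d\mu_N=\int\Theta(f)J_N(f)\,d\mu_N .
\]
On bounded sets, $J_N$ converges uniformly to $J_\infty$, which is continuous, positive and bounded there. The identity therefore holds for $N=\infty$. It is the Gibbs property of $\mu$. It shows that the support of the law of $f$ is invariant under a dense set of translations. Since $g$ is independent of $f$ and is a multiple of a Brownian motion, the support of $\mu$ is $\X$.

It remains to prove singularity. Let $U^{(j)}=U_\infty[2^{-j-1},2^{-j}]$. By \eqref{pot} and Fatou's lemma, $\E_\mu e^{\beta U^{(j)}}\leq C$. Hence $U^{(j)}=O(\log j)$ almost surely under $\mu$.

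Under the Gibbs measure of the linear equation, $f$ is a centered Gaussian field with covariance $(\beta\mathcal L)^{-1}$, where $\mathcal L=-\partial_r^2+c_dr^{-2}$ with Dirichlet conditions. Choose $\chi\in C_c^\infty(\frac12,1)$ with $\int\chi\mathcal L\chi=1$, and put $\chi_j=2^{-j/2}\chi(2^j\cdot)$. The variables $X_j=\sqrt\beta\int f\mathcal L\chi_j$ are then independent standard Gaussians. Almost surely, $|X_j|\geq\sqrt{\log j}$ for infinitely many $j$. H\"older's inequality gives $|X_j|^q\leq C_\beta U^{(j)}$. As $q>2$, the sequence $U^{(j)}/\log j$ is almost surely unbounded. The two measures are therefore mutually singular.
\end{proof}

\end{document}
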